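\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\FP}{\mathrm{FP}}
\DeclareMathOperator{\Nov}{Nov}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Num}{Num}

\begin{document}

\title[Cusps of maximal rank]{Finitely generated Kleinian groups and cusps of maximal rank}
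\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\ge 4$ we construct a complete hyperbolic $n$-manifold with finitely generated fundamental group and infinitely many cusps, all of maximal rank. This disproves a conjecture of M.~Kapovich. Every cusped arithmetic hyperbolic manifold of dimension at least $4$ is covered by such an example. Given $k$, the fundamental group can be taken of type $\FP_k(\Q)$ once $n$ is large.
\end{abstract}

\subjclass[2020]{22E40; 20F65, 30F40, 14J50}
\keywords{Kleinian group, cusp, arithmetic lattice, algebraic fibration}
\maketitle

\section{Introduction}

By a theorem of Sullivan \cite{Su}, a complete hyperbolic $3$-manifold with finitely generated fundamental group has only finitely many cusps. This fails in dimension $4$, where Kapovich \cite{Ka} and Kapovich--Potyagailo \cite{KP} found examples with infinitely many cusps of rank one. Our subject is the following conjecture of Kapovich \cite{Ka}, which we state in the form recorded by Italiano--Martelli--Migliorini \cite[Introduction]{IMM}.

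\begin{conjecture}\label{KC}
No complete hyperbolic $n$-manifold with finitely generated fundamental group has infinitely many cusps, all of maximal rank.
\end{conjecture}

A {\it cusp} of $\HH^n/N$ is an $N$-orbit of parabolic fixed points of $N$. Its {\it rank} is the rank of the virtually abelian stabilizer of such a point. The rank is at most $n-1$, and it is {\it maximal} when it equals $n-1$.

Our first result shows that the conjecture fails in every dimension beyond the range of Sullivan's theorem.

\begin{theorem}\label{Thcusp}
Let $n\ge 4$. There is a complete orientable hyperbolic $n$-manifold $M$ such that:
\begin{itemize}
\item[(1)] $\pi_1(M)$ is finitely generated;
\item[(2)] $M$ has infinitely many cusps; and
\item[(3)] every cusp of $M$ has maximal rank, with an $(n-1)$-torus as cross-section.
\end{itemize}
\end{theorem}

The manifold $M$ is an infinite cyclic cover of an arithmetic manifold, whose commensurability class can be prescribed. For an integral lattice $L$ of signature $(n,1)$, let $O^+(L)\le \Isom(\HH^n)$ be the group of isometries of $L$ preserving each half of the light cone. Up to conjugacy, every non-uniform arithmetic lattice in $\Isom(\HH^n)$ is commensurable with some $O^+(L)$; see \cite{LM}.

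\begin{theorem}\label{Thchar}
Let $L$ be an integral lattice of signature $(n,1)$ with $n\ge 4$, and let $\Gamma\le\Isom(\HH^n)$ be commensurable with $O^+(L)$. Then there are a torsion-free subgroup $\Gamma'\le\Gamma$ of finite index and a surjective homomorphism $\chi:\Gamma'\to\Z$ such that:
\begin{itemize}
\item[(1)] $\chi(p)=0$ for every parabolic element $p\in\Gamma'$; and
\item[(2)] $\Ker(\chi)$ is finitely generated.
\end{itemize}
\end{theorem}

A group $N$ is {\it of type} $\FP_k(\Q)$ if the trivial module $\Q$ has a projective resolution over $\Q N$ which is finitely generated in degrees $\le k$. For $k=1$ this is equivalent to finite generation. The conjecture remains false under any one of these stronger hypotheses:

\begin{theorem}\label{Thfp}
Let $k\ge 2$ and $n\ge 3^k\,(k+1)!\,(2k+2)$. Then $\Ker(\chi)$ in Theorem $\ref{Thchar}$ and $\pi_1(M)$ in Theorem $\ref{Thcusp}$ can be taken of type $\FP_k(\Q)$.
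\end{theorem}

\begin{remark}
(1) The closest earlier result known to us is \cite[Theorem 1]{IMM}. For $5\le n\le 8$ it gives hyperbolic $n$-manifolds with finitely generated fundamental group (finitely presented if $n=7,8$) and infinitely many cusps of maximal rank. These manifolds also have cusps of rank $n-2$, so, as the authors point out, they leave Conjecture \ref{KC} open.

(2) Virtual homomorphisms to $\Z$ with finitely generated kernel, or with kernel of type $\FP_k(\Q)$, are provided by Kielak \cite{Ki} and Fisher \cite{Fi}. The new point is to make $\chi$ vanish on all cusps at once. Their theorems give open sets of characters, and these need not meet the proper linear subspace defined by this condition.

(3) We do not claim that our groups are finitely presented; see Question \ref{Qfp}.
\end{remark}

Here is a consequence for automorphism groups of algebraic surfaces. The full automorphism group of a very general Enriques surface has exactly $527$ orbits on the set of elliptic fibrations (Barth--Peters \cite{BP}).

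\begin{corollary}\label{CorEnr}
Let $S$ be a very general complex Enriques surface. Then $\Aut(S)$ has a finitely generated subgroup $N$ which contains a finite-index subgroup of the stabilizer of every elliptic fibration of $S$, and which has infinitely many orbits on the set of these fibrations.
\end{corollary}

The proofs go through closed totally geodesic submanifolds, which stay away from the cusps. In Section 3 we map a congruence subgroup to a right-angled Coxeter group, so that parabolic elements acquire finite order while the groups of finitely many given closed submanifolds inject. Congruence conditions were used to map arithmetic lattices to right-angled Coxeter groups by Bergeron--Haglund--Wise \cite{BHW}; we add relations coming from the cusps. In Section 4, Kielak's theorem gives a character of the image which behaves well on all lifts of these submanifolds. We pass from the submanifolds to the whole lattice in the manner of Meier--Meinert--VanWyk \cite{MMV}. Sections 5 and 6 show that there are enough closed submanifolds for this purpose. Earlier uses of fibered $3$-dimensional submanifolds to produce pathological Kleinian groups are in \cite{KP} and \cite{KPV}.

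\section{Conventions and preliminary results}

\begin{setup}{\bf Conventions.}
We fix an integral lattice $L$ of signature $(n,1)$, $n\ge4$, with bilinear form $x\cdot y$, and set $V=L\otimes\Q$. A vector $x\in V_{\R}$ is {\it positive} if $x^2>0$ and {\it negative} if $x^2<0$. The space $\HH^n$ is one sheet of $\{x^2=-1\}$, and $O^+(V)$ is the group of rational isometries preserving it. We set
$$\Gamma(m)=\{g\in O^+(L)\ |\ g \text{ acts trivially on } L/mL\}.$$
Thus $\Gamma(1)=O^+(L)$. By Meyer's theorem, an indefinite rational quadratic form in at least five variables is isotropic \cite[Ch.~IV]{Se}. So $\Gamma(1)$ is a non-uniform lattice. By Minkowski's lemma, $\Gamma(3)$ is torsion-free.

A subspace $E$ containing a negative vector has signature $(\dim E-1,1)$, and $E^\perp$ is positive definite. We write $\HH(E)=E_{\R}\cap\HH^n$. For a positive vector $u$, let $P_u=\HH(u^\perp)$ and let $r_u$ be the reflection in this hyperplane. The closures of $P_u$ and $P_v$ in $\HH^n\cup\partial\HH^n$ are disjoint if and only if $(u\cdot v)^2>u^2v^2$. In this case $P_u$ and $P_v$ are {\it ultraparallel}.

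If $p\in\Gamma(1)$ is parabolic, its fixed point at infinity is the radical of the rational subspace $\Ker(p-1)$. So it is represented by a primitive isotropic vector $f\in L$ with $pf=f$.

Let $K=\Q(\sqrt2)\subset\R$. We regard $V_K=V\otimes K$ as a subset of $V_{\R}$, and denote Galois conjugation on $K$ and on $V_K$ by a bar.
\end{setup}

The next lemma is a form of the compactness criterion for arithmetic groups.

\begin{lemma}\label{cpt}
The following are true.
\begin{itemize}
\item[(1)] Let $E\subseteq V$ be an anisotropic subspace containing a negative vector. Then the elements of $\Gamma(1)$ which are the identity on $E^\perp$ form a group acting cocompactly on $\HH(E)$.
\item[(2)] Let $E\subseteq V_K$ be a $K$-subspace containing a negative vector, with $E\perp\bar E$. Then the elements of $\Gamma(1)$ which preserve $E$ and are the identity on $(E+\bar E)^\perp$ form a group acting cocompactly on $\HH(E)$.
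\end{itemize}
\end{lemma}

\begin{proof}
In (1), $t\mapsto t\oplus 1$ embeds $SO(E)$ in $SO(V)$ as a $\Q$-subgroup. In (2), $\bar E$ is positive definite, so $E$ is anisotropic over $K$. Here $t\mapsto t\oplus\bar t\oplus1$ embeds $\mathrm{Res}_{K/\Q}SO(E)$ in $SO(V)$ as a $\Q$-subgroup. In both cases the subgroup is $\Q$-anisotropic, so its arithmetic subgroups are cocompact in its real points \cite{BH}. The identity component of the real points is transitive on $\HH(E)$.
\end{proof}

\begin{setup}\label{rfrs}{\bf RFRS groups.}
A group $G$ is {\it RFRS} if it has a chain $G=G_0\ge G_1\ge\cdots$ of normal subgroups of finite index, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i,\Q)$. Such groups are torsion-free, and their subgroups are RFRS. Every finitely generated right-angled Coxeter group has an RFRS subgroup of finite index (Agol \cite[Theorem 2.2]{Ag}).

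For a finitely generated RFRS group $G$, let $\DD(G)\supseteq\Q G$ be the Linnell skew field. If $A\le G$ has a finite classifying space, then $\DD(A)\subseteq\DD(G)$, and the dimension of $H_i(A,\DD(G))$ over $\DD(G)$ is the $\ell^2$-Betti number $b_i^{(2)}(A)$; see \cite{Ki}. If $A$ is the fundamental group of a closed hyperbolic $d$-manifold, with $d\ge1$, then $b^{(2)}_i(A)=0$ unless $2i=d$ (Dodziuk \cite{Do}).
\end{setup}

\begin{definition}{\bf Novikov rings.}
Let $\psi:G\to\R$ be a homomorphism. The ring $\Nov(G,\psi)$ consists of the formal sums $\sum a_g g$, with $a_g\in\Q$, whose support meets $\{\psi\le c\}$ in a finite set for every $c\in\R$. We use the same letter $\psi$ for restrictions to subgroups. Note that $\Nov(G,0)=\Q G$, so $H_0(G,\Nov(G,0))\ne0$.
\end{definition}

The following is Kielak \cite[Theorem 5.2]{Ki}.

\begin{lemma}\label{Kielak}
Let $G$ be a finitely generated RFRS group. Let $C_*$ be a non-negatively graded complex of finitely generated free $\Q G$-modules, with $H_i(\DD(G)\otimes_{\Q G}C_*)=0$ for $i\le k$. Then there are a subgroup $G'\le G$ of finite index and a non-empty open set $\mathcal O=-\mathcal O$ in $H^1(G',\R)$ such that
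$$H_i(\Nov(G',\psi)\otimes_{\Q G'}C_*)=0\qquad (i\le k,\ \psi\in\mathcal O).$$
\end{lemma}

For the next result, which goes back to Sikorav and Bieri--Renz \cite{BR}, see \cite[Theorem 3.11]{Ki} when $k=1$ and \cite[\S\S5--6]{Fi} in general.

\begin{lemma}\label{Sikorav}
Let $G$ be a group with a finite classifying space, and $\chi:G\to\Z$ a surjective homomorphism. Suppose that $H_i(G,\Nov(G,\pm\chi))=0$ for both signs and all $i\le k$. Then $\Ker(\chi)$ is of type $\FP_k(\Q)$. In particular, it is finitely generated if $k\ge1$.
\end{lemma}

\begin{lemma}\label{res}
Let $A\le G$ be groups and $\psi:G\to\R$ a homomorphism. Then $H_i(A,\Nov(G,\psi))=0$ for all $i\le l$ if and only if $H_i(A,\Nov(A,\psi))=0$ for all $i\le l$.
\end{lemma}

\begin{proof}
Splitting a series into its parts supported on $A$ and off $A$ shows that $\Nov(A,\psi)$ is a direct summand of the right $\Q A$-module $\Nov(G,\psi)$. This gives one implication.

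Conversely, let $F_*$ be a free resolution of $\Q$ over $\Q A$. If the complex of free modules $\Nov(A,\psi)\otimes_{\Q A}F_*$ is exact in degrees $\le l$, then it has a chain contraction in these degrees. The contraction persists after extending scalars to $\Nov(G,\psi)$.
\end{proof}

\section{Quotients killing the parabolic elements}

Fix $o\in\HH^n$, and let $B(R)$ be the open ball of radius $R$ about $o$. Set $\Omega_R=\Gamma(1)\cdot B(R)$. In this section we construct quotients which lose the cusps but retain all closed geodesics lying in $\Omega_R$.

\begin{proposition}\label{Cox}
For every $R>0$ there are an integer $m\ge1$, a finitely generated right-angled Coxeter group $W$ and a homomorphism $\varphi:\Gamma(m)\to W$ such that:
\begin{itemize}
\item[(1)] $\varphi(p)^2=1$ for every parabolic $p\in\Gamma(m)$; and
\item[(2)] $\varphi(g)\ne1$ for every loxodromic $g\in\Gamma(m)$ whose axis lies in $\Omega_R$.
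\end{itemize}
\end{proposition}

\begin{proof}
{\it Step 1. The walls.}
Consider the compact set of pairs $(z,P)$, where $z\in\overline{B(R)}$ and $P$ is an arbitrary hyperplane at distance $1$ from $z$. For each pair there is a hyperplane ultraparallel to $P$ which strictly separates $z$ from $P$, namely the perpendicular bisector of the shortest segment from $z$ to $P$. These conditions are open in $z$ and in both hyperplanes, and rational hyperplanes are dense. So finitely many rational hyperplanes serve for all pairs.

Let $b$ be an upper bound for the squares of their primitive normal vectors in $L$. Call $P_u$ a {\it wall} if $u\in L$ is primitive and $0<u^2\le b$. A wall determines $u$ up to sign. The set of walls is $\Gamma(1)$-invariant, so we have:
\begin{itemize}
\item[$(*)$] If $z\in\Omega_R$ and $P$ is a hyperplane at distance $1$ from $z$, then some wall is ultraparallel to $P$ and strictly separates $z$ from $P$.
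\end{itemize}
The set of walls is locally finite. Indeed, if a wall $P_u$ meets $B(r)$, then $|u\cdot o|\le\sqrt b\,\sinh r$. This bounds the value at $u$ of the positive definite form $x^2+2(x\cdot o)^2$.

\smallskip
{\it Step 2. The group $W$.}
Let $\Phi=-\Phi$ be the finite set of primitive normal vectors of the walls meeting $B(R+1)$. Choose $m$ so large that distinct vectors of $\Phi$ are incongruent modulo $mL$, and
$$m>b+|u\cdot u'|\qquad\text{for all } u,u'\in\Phi.$$
The {\it letter} of a wall $P_u$ is the class of $u$ in $(L/mL)/\pm1$. It is unchanged by the action of $\Gamma(m)$. Let $W$ be the right-angled Coxeter group generated by the letters of all walls, in which two distinct letters commute exactly when they are the letters of two walls whose closures in $\HH^n\cup\partial\HH^n$ meet. We claim:
\begin{itemize}
\item[$(**)$] Two distinct walls within distance $1$ of a common point of $\Omega_R$ have distinct letters. If they are ultraparallel, their letters do not commute.
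\end{itemize}
Let the walls be $P_u$ and $P_{u'}$. Some element of $\Gamma(1)$ carries both $u$ and $u'$ into $\Phi$. Hence $u\not\equiv\pm u'$ modulo $mL$, and $m>b+|u\cdot u'|$. Suppose that the letters commute. Then there are walls $P_v,P_{v'}$ whose closures meet, with $v\equiv u$ and $v'\equiv u'$. The integers $v^2$, $v'^2$, $v\cdot v'$ have absolute value at most $b$, and are congruent modulo $m$ to $u^2$, $u'^2$, $u\cdot u'$. By the choice of $m$, these congruences are equalities. So $P_u$ and $P_{u'}$ are not ultraparallel. This proves $(**)$.

\smallskip
{\it Step 3. The homomorphism.}
For points $x,y$ lying on no wall, take a generic path from $x$ to $y$. Let $w(x,y)\in W$ be the ordered product of the letters of the walls it crosses. Two such paths differ by a sequence of moves of two kinds. The first inserts or deletes a crossing of a wall followed by the opposite crossing. The second pushes the path across a codimension two intersection of walls, which reverses the order in which the walls containing it are crossed. These walls meet one another, so their letters commute. Thus $w(x,y)$ is independent of the path.

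We have $w(x,y)w(y,z)=w(x,z)$, and $w(gx,gy)=w(x,y)$ for $g\in\Gamma(m)$. Fix $x_0$ on no wall and set $\varphi(g)=w(x_0,gx_0)$. Then $\varphi$ is a homomorphism, and $\varphi(g)$ is conjugate to $w(x,gx)$ for every $x$ on no wall.

\smallskip
{\it Step 4. Proof of} (1).
Let $f\in L$ be an isotropic vector fixed by $p$. The horoball
$$O_f=\{x\in\HH^n\ |\ |x\cdot f|<1/\sqrt b\}$$
is convex and $p$-invariant. Suppose that a wall $P_u$ contains a point $x\in O_f$. The vectors $u$ and $f+(x\cdot f)x$ lie in the positive definite space $x^\perp$, and the second has square $(x\cdot f)^2$. By the Cauchy--Schwarz inequality, $|u\cdot f|\le\sqrt b\,|x\cdot f|<1$. So the integer $u\cdot f$ is zero.

Thus the closures of all walls meeting $O_f$ contain the point $[f]$, and their letters commute pairwise. Computing $w(x,px)$ along a path in $O_f$, we get (1).

\smallskip
{\it Step 5. Proof of} (2).
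Suppose that $\varphi(g)=1$. Replacing $g$ by a power, we may assume that its translation length exceeds $2$. Choose $x$ on no wall and close to the axis, and then $x'$ close to $gx$. We can arrange that the geodesic segment $I=[x,x']$ is generic, lies in the open set $\Omega_R$, has length greater than $2$, and satisfies $w(x,x')=w(x,gx)=1$.

Applying $(*)$ to a hyperplane perpendicular to $I$ shows that $I$ crosses some wall. So the word read along $I$ is non-empty and represents $1$. By Tits' solution of the word problem \cite[Theorem 3.4.2]{Da}, it has two occurrences of a letter $s$ such that every letter between them commutes with $s$. Let $P\ne P'$ be the corresponding walls, crossed at $y$ and $y'$.

By the first part of $(**)$, the distance from $y'$ to $P$ exceeds $1$. So some $z\in[y,y']$ is at distance exactly $1$ from $P$. Let $Q$ be the wall given by $(*)$ for $(z,P)$. It crosses $I$ between $y$ and $z$, so its letter commutes with $s$. It also crosses the shortest segment from $z$ to $P$, so it is within distance $1$ of $z$. Since $Q$ is ultraparallel to $P$, this contradicts the second part of $(**)$.
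\end{proof}

\begin{corollary}\label{quot}
Let $\Lambda\le\Gamma(1)$ have finite index and let $R>0$. There are a subgroup $\Gamma_1\le\Lambda$ of finite index and a surjection $\varphi:\Gamma_1\to G$ onto a finitely generated RFRS group, such that $\Ker(\varphi)$ contains every parabolic element of $\Gamma_1$ and no loxodromic element with axis in $\Omega_R$.
\end{corollary}

\begin{proof}
Take $\varphi$ from Proposition \ref{Cox} and an RFRS subgroup $W'\le W$ of finite index (see \ref{rfrs}). Set $\Gamma_1=\Lambda\cap\varphi^{-1}(W')$ and $G=\varphi(\Gamma_1)$. Parabolic elements map to $1$ because $W'$ is torsion-free.
\end{proof}

\section{Characters vanishing on the cusps}

In this section we reduce our theorems to the construction of a suitable complex.

Let $X$ be a semi-simplicial set on which $\Gamma(1)$ acts. Its rational chain complex $C_*(X)$ consists of permutation modules. Let $B_*$ be the homogeneous bar resolution of $\Q$ over $\Q\Gamma(1)$. Thus $B_j$ has as $\Q$-basis the set $\Gamma(1)^{j+1}$, on which $\Gamma(1)$ acts freely.

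\begin{definition}\label{adm}
We call $X$ {\it $k$-admissible} if the following two conditions hold.
\begin{itemize}
\item[(1)] For $j\le k$, the stabilizer of each $j$-simplex $\sigma$ preserves a totally geodesic subspace $\HH_\sigma\subseteq\HH^n$ of dimension greater than $2(k-j)$, and acts cocompactly on it.
\item[(2)] There is an equivariant, augmentation-preserving chain map $B_{\le k}\to C_*(X)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{crit}
Let $k\ge1$, and suppose that a $k$-admissible $X$ exists. Let $\Lambda\le\Gamma(3)$ have finite index. Then there are a subgroup $\Gamma'\le\Lambda$ of finite index and a surjection $\chi:\Gamma'\to\Z$ which vanishes on all parabolic elements and has kernel of type $\FP_k(\Q)$.
\end{theorem}

\begin{proof}
{\it Step 1. Reduction to finitely many orbits.}
The manifold $\HH^n/\Lambda$ is the interior of a compact manifold. So there is a finite resolution $F_*$ of $\Q$ by finitely generated free $\Q\Lambda$-modules. Composing a comparison map $F_*\to B_*$ with the map in Definition \ref{adm}(2), we get an augmentation-preserving $\Lambda$-chain map
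$$a:F_{\le k}\longrightarrow C_*(Y).$$
Here $Y\subseteq X$ is a $\Lambda$-invariant subcomplex of dimension at most $k$ with finitely many orbits of simplices.

We may choose the spaces $\HH_\sigma$ equivariantly. By cocompactness, there is an $R$ such that $\HH_\sigma\subseteq\Omega_R$ for every simplex $\sigma$ of $Y$. Take $\varphi:\Gamma_1\to G$ from Corollary \ref{quot}. The stabilizer of $\sigma$ in $\Gamma_1$ acts freely, properly and cocompactly on $\HH_\sigma$. Its non-trivial elements are therefore loxodromic with axes in $\HH_\sigma$. So $\varphi$ maps it isomorphically onto a subgroup $A_\sigma\le G$. By \ref{rfrs} and Definition \ref{adm}(1),
$$H_i(A_\sigma,\DD(G))=0\qquad(i\le k-\dim\sigma).$$

\smallskip
{\it Step 2. Choice of the character.}
Let $\sigma$ run over representatives of the finitely many $\Gamma_1$-orbits of simplices of $Y$. Let $F^\sigma_*$ be a finite resolution of $\Q$ by finitely generated free $\Q A_\sigma$-modules. Define a complex by
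$$C_i=\bigoplus_\sigma\ \Q G\otimes_{\Q A_\sigma}F^\sigma_{i-\dim\sigma},$$
with the direct sum of the differentials. By Step 1, it satisfies the hypothesis of Lemma \ref{Kielak}. Take $G'$ and $\mathcal O$ from that lemma, and a rational class $\psi\in\mathcal O$. Set
$$\Gamma'=\varphi^{-1}(G'),\qquad \chi=\psi\circ\varphi.$$
Then $\chi$ vanishes on all parabolic elements of $\Gamma'$.

As a complex over $\Q G'$, the summand $\Q G\otimes_{\Q A_\sigma}F_*^\sigma$ splits according to the double cosets $G'gA_\sigma$. The piece indexed by $g$ is induced from a free resolution for the group $G'\cap gA_\sigma g^{-1}$. Hence, for every $g\in G$,
$$H_i(G'\cap gA_\sigma g^{-1},\ \Nov(G',\pm\psi))=0\qquad(i\le k-\dim\sigma).$$
Every simplex $\tau$ of $Y$ has the form $\gamma\sigma$ with $\gamma\in\Gamma_1$. The map $\varphi$ takes its stabilizer $\Gamma'_\tau$ isomorphically onto $G'\cap gA_\sigma g^{-1}$, where $g=\varphi(\gamma)$. We apply Lemma \ref{res} first inside $G'$ and then inside $\Gamma'$, and obtain
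\begin{equation}\label{van}
H_i(\Gamma'_\tau,\ \Nov(\Gamma',\pm\chi))=0\qquad(i\le k-\dim\tau).
\end{equation}
The case $i=0$ shows that $\chi\ne0$. A positive rescaling does not change the Novikov rings, so we may assume that $\chi(\Gamma')=\Z$.

\smallskip
{\it Step 3. From the stabilizers to $\Gamma'$.}
Let $\mathcal N$ be either of the rings $\Nov(\Gamma',\pm\chi)$. Let $T_*=F_*\otimes_{\Q}C_*(Y)$, with the diagonal action. Filter $\mathcal N\otimes_{\Q\Gamma'}T_*$ by the degree in $C_*(Y)$. By Shapiro's lemma, the resulting spectral sequence has
$$E^1_{j,i}=\bigoplus_{\tau\in\Gamma'\backslash Y_j}H_i(\Gamma'_\tau,\mathcal N).$$
By \eqref{van}, the complex $\mathcal N\otimes_{\Q\Gamma'}T_*$ is exact in degrees $\le k$.

Since $F_*\otimes_{\Q}F_*$ is a resolution of $\Q$, there is an equivariant, augmentation-preserving chain map $\Delta:F_*\to F_*\otimes_{\Q}F_*$. Let $\epsilon$ be the augmentation of $C_*(Y)$, and consider
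$$\alpha=(1\otimes a)\circ\Delta:F_{\le k}\to T_*,\qquad \beta=1\otimes\epsilon:T_*\to F_*.$$
The composite $\beta\alpha$ preserves the augmentation. So it extends to a chain endomorphism of $F_*$ which is homotopic to the identity.

Now let $z$ be a cycle of degree $\le k$ in $\mathcal N\otimes_{\Q\Gamma'}F_*$. Then $\alpha(z)$ is a cycle, hence a boundary. So $\beta\alpha(z)$ is a boundary, and therefore so is $z$. Thus $H_i(\Gamma',\mathcal N)=0$ for $i\le k$, and Lemma \ref{Sikorav} completes the proof.
\end{proof}

\section{Closed three-manifolds; proofs of Theorems \ref{Thcusp} and \ref{Thchar}}

In this section we construct a $1$-admissible graph for every $n\ge4$. Its vertices correspond to closed totally geodesic $3$-dimensional submanifolds. The existence of one such submanifold is well known; we include the proof.

\begin{lemma}\label{U}
$V$ contains an anisotropic subspace $U$ of signature $(3,1)$.
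\end{lemma}

\begin{proof}
By Meyer's theorem, a subspace of signature $(4,1)$ is the orthogonal sum of a hyperbolic plane and a positive definite ternary form $q$. Let $\delta>0$ be the determinant of $q$. By Hilbert reciprocity, $q$ is anisotropic at an even number of places. It is anisotropic over $\R$, hence also over some $\Q_p$. Then $q$ does not represent $-\delta$ over $\Q_p$; see \cite[Ch.~IV, Theorem 6 and its Corollary]{Se}.

The negative number $1-p^3$ is a square in $\Q_p$. So $q\perp\langle(1-p^3)\delta\rangle$ is anisotropic of signature $(3,1)$. It embeds in $V$, since a hyperbolic plane represents every rational number.
\end{proof}

Let $X$ be the following directed graph. Its vertices are the subspaces $gU$, for $g\in O^+(V)$. Its edges are the ordered pairs $(U',U'')$ of vertices such that $U'\cap U''$ has dimension at least $3$ and contains a negative vector.

\begin{lemma}\label{conn}
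$X$ is connected.
\end{lemma}

\begin{proof}
Let $J\le O^+(V)$ be the stabilizer of the component containing $U$. We have to show that $J=O^+(V)$.

Let $v\in V$ be positive. Suppose first that $P_v$ meets $\HH(U)$. Then $U\cap v^\perp$ has dimension at least $3$, contains a negative vector, and lies in $U\cap r_vU$. So $r_v\in J$.

Suppose next that $P_v$ misses $\HH(U)$. Fix a negative vector $x\in U$, and denote by $[x]$ the corresponding point of $\HH(U)$. Some real reflection fixing $[x]$ carries a ray of $\HH(U)$ issuing from $[x]$ to the ray from $[x]$ which crosses $P_v$ perpendicularly. Approximate it by $r_u$, with $u\in V\cap x^\perp$. Then $r_u\in J$ by the first case, and $r_u\HH(U)$ still meets $P_v$. So $r_uP_v$ meets $\HH(U)$, and the first case gives $r_ur_vr_u\in J$. Hence $r_v\in J$ again.

Finally, these reflections generate $O^+(V)$. Indeed, if $g\in O^+(V)$ and $gx\ne x$, then $v=x-gx$ is positive and $r_vg$ fixes $x$. The stabilizer of $x$ is the orthogonal group of the positive definite space $x^\perp$, which is generated by reflections.
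\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{Thchar}.}
We check that $X$ is $1$-admissible. By Lemma \ref{cpt}(1), the stabilizer of a vertex $U'$ acts cocompactly on the $3$-dimensional space $\HH(U')$. The stabilizer of an edge $(U',U'')$ preserves the anisotropic space $E=U'\cap U''$. It contains every element of $\Gamma(1)$ which is the identity on $E^\perp$, because such an element preserves every subspace containing $E$. So it acts cocompactly on $\HH(E)$, which has dimension at least $2$.

For condition (2), send $\gamma\in B_0$ to the vertex $\gamma U$. Using Lemma \ref{conn}, send $(1,\gamma)\in B_1$ to an edge path from $U$ to $\gamma U$, and extend equivariantly. The theorem now follows from Theorem \ref{crit} with $\Lambda=\Gamma\cap\Gamma(3)$. \qed
\end{setup}

\begin{setup}\label{pfcusp}{\bf Proof of Theorem \ref{Thcusp}.}
Apply Theorem \ref{Thchar} to $\Gamma=\Gamma(3)$. Set $N=\Ker(\chi)$ and $M=\HH^n/N$. Elements of $\Gamma(3)$ have determinant $1$, so $M$ is orientable, and (1) holds.

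Let $\xi=[f]$ be a parabolic fixed point of $\Gamma'$, with $f\in L$ primitive. Its stabilizer $\Gamma'_\xi$ acts cocompactly on the horospheres centred at $\xi$. It acts on the positive definite lattice $(L\cap f^\perp)/\Z f$ trivially modulo $3$, hence trivially by Minkowski's lemma. So $\Gamma'_\xi\cong\Z^{n-1}$ consists of translations of these horospheres, and $\Gamma'_\xi\le N$. Thus $N$ and $\Gamma'$ have the same parabolic fixed points, with the same stabilizers. This proves (3).

Such a point $\xi$ exists because $\Gamma'$ is non-uniform. The $N$-orbits in $\Gamma'\xi$ correspond bijectively to the elements of
$$N\backslash\Gamma'/\Gamma'_\xi=\Z/\chi(\Gamma'_\xi)=\Z.$$
This proves (2). \qed
\end{setup}

\begin{setup}{\bf Proof of Corollary \ref{CorEnr}.}
Let $L$ be $\Num(S)$ with the negative of its intersection form; it has signature $(9,1)$. By \cite{BP}, the action on $L$ identifies $\Aut(S)$ with $\Gamma(2)$, and the elliptic fibrations of $S$ correspond bijectively to the rational isotropic lines. These lines are the parabolic fixed points of every finite-index subgroup of $\Gamma(1)$. Apply Theorem \ref{Thchar} to $\Gamma(6)$, set $N=\Ker(\chi)$, and argue as in \ref{pfcusp}. \qed
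\end{setup}

\section{Galois conjugate subspaces; proof of Theorem \ref{Thfp}}

By Meyer's theorem, rational subspaces give no closed submanifolds of dimension greater than $3$. In this section we use subspaces defined over $K$ instead.

Consider the non-degenerate Hermitian form $h(x,y)=x\cdot\bar y$ on $V_K$. All subspaces below are $K$-subspaces. The $h$-orthogonal complement of $S$ is $\bar S^\perp$. Call $E$ {\it $h$-isotropic} if $h$ vanishes on $E\times E$, that is, if $E\perp\bar E$. Set $d=2k+2$ and
$$\PP=\{E\subseteq V_K\ |\ E \text{ is $h$-isotropic, contains a negative vector, and } \dim E\ge d\}.$$
We order $\PP$ by inclusion and identify it with its order complex. For a subspace $S$, let $\PP(S)$ be the subposet of members contained in $S$.

\begin{lemma}\label{iso}
Let $A\subseteq V_K$ be a subspace.
\begin{itemize}
\item[(1)] If $\dim A\ge2r+1$, then every $h$-isotropic subspace of $A$ of dimension at most $r$ lies in an $h$-isotropic subspace of $A$ of dimension $r$.
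\item[(2)] If $\dim A\ge2d+1$, the rank of $h|A$ is at least $3$, and $A$ contains a negative vector, then $A$ contains a $d$-dimensional member of $\PP$.
\end{itemize}
\end{lemma}

\begin{proof}
On a Hermitian space of dimension at least $3$ over $K$, the function $h(x,x)$ is a rational quadratic form $\sum a_i(x_i^2-2y_i^2)$ in at least six variables. It is degenerate or indefinite, so it has a non-trivial zero.

(1) Let $Z\subseteq A$ be $h$-isotropic of dimension $i<r$. The Hermitian space $(A\cap\bar Z^\perp)/Z$ has dimension at least $2r+1-2i\ge3$. So $Z$ can be enlarged.

(2) By (1), it suffices to find a negative $y\in A$ with $h(y,y)=0$. Let $x\in A$ be negative. We may assume that $h(x,x)\ne0$. On the quotient of $A$ by the radical of $h|A$, the rational quadratic form above is non-degenerate and isotropic, so its zeros span the quotient. Hence there is a $z\in A$ with $h(z,z)=0$ and $h(z,x)\ne0$. Rescale $z$ so that $h(z,x)=1$. For $t\in\Q$ put
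$$c=-\tfrac12h(x,x)+t\sqrt2,\qquad y=x+cz.$$
Then $h(y,y)=h(x,x)+c+\bar c=0$. We can choose $t$ so that the real number $c$ is arbitrarily small, and then $y$ is negative.
\end{proof}

The next lemma is the main step. A unit of $K$ lets us move a subspace very little while moving its Galois conjugate into the positive definite range.

\begin{lemma}\label{cone}
Let $s\ge d$ and $n\ge3s$. Let $S\subseteq V_K$ have dimension at most $s$, and let $\mathcal A\subseteq\PP(S)$ be a non-empty finite subposet. Then there is a subspace $S'\supseteq S$ of dimension at most $3s$ such that the inclusion $\mathcal A\to\PP(S')$ is null-homotopic.
\end{lemma}

\begin{proof}
The space $\bar S^\perp$ has dimension at least $2s+1$. By Lemma \ref{iso}(1), it contains an $h$-isotropic subspace $Z$ with $\dim Z=\dim S$. Then $E+Z\in\PP$ for every $E\in\mathcal A$. Since $\bar Z\perp S$ and $S$ contains a negative vector, $\bar Z$ is positive definite.

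Choose a $K$-linear isomorphism $T:S\to Z$. Let $\eta=\sqrt2-1$, so that $|\eta|<1<|\bar\eta|$. For an integer $l>0$ define
$$\theta:S\to V_K,\qquad \theta(x)=x+\eta^lT(x).$$
As $l\to\infty$, the map $\theta$ tends to the inclusion. So, for large $l$, it is injective and $\theta(E)$ contains a negative vector for each of the finitely many $E\in\mathcal A$. Since $\theta(E)\subseteq E+Z$, we get $\theta(E)\in\PP$.

On the other hand, let $(x_i)$ be a basis of $S$. Then $\overline{\theta(S)}$ is spanned by the vectors
$$\overline{T(x_i)}+\bar\eta^{\,-l}\,\bar x_i,$$
which tend to a basis of $\bar Z$. So $\overline{\theta(S)}$ is positive definite for large $l$. Fix an $l$ with all these properties.

The space $A=\overline{\theta(S)}^{\,\perp}$ contains a negative vector and has dimension at least $2s+1$. The radical of $h|A$ is $A\cap\theta(S)$, so $h|A$ has rank at least $s+1\ge3$. By Lemma \ref{iso}(2), $A$ contains some $E_0\in\PP$ of dimension $d$. Then $\theta(E)+E_0\in\PP$ for every $E\in\mathcal A$.

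Set $S'=S+Z+E_0$. We have five order-preserving maps $\mathcal A\to\PP(S')$, related by
$$E\ \subseteq\ E+Z\ \supseteq\ \theta(E)\ \subseteq\ \theta(E)+E_0\ \supseteq\ E_0.$$
Comparable order-preserving maps are homotopic \cite[1.3]{Qu}. The first map is the inclusion and the last is constant.
\end{proof}

\begin{setup}{\bf Proof of Theorem \ref{Thfp}.}
We show that $\PP$ is $k$-admissible.

Let $E_0\subset\dots\subset E_j$ be a simplex. Its stabilizer preserves $\HH(E_0)$, which has dimension at least $2k+1$. Each $E_i$ is the direct sum of $E_0$ and $E_i\cap E_0^\perp$, and the second summand lies in $(E_0+\bar E_0)^\perp$. So the stabilizer contains the group attached to $E_0$ in Lemma \ref{cpt}(2). Condition (1) of Definition \ref{adm} follows.

For condition (2), set
$$s_j=3^j\,(j+1)!\,d,\qquad\text{so that}\qquad s_j=3(j+1)s_{j-1}\quad\text{and}\quad n\ge s_k.$$
By induction on $j\le k$ we define the chain map $a$ on $B_j$, in such a way that every tuple in $\Gamma(1)^{j+1}$ is sent into $C_j(\PP(S))$ for some $S$ of dimension at most $s_j$.

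By Lemma \ref{iso}(2) with $A=V_K$, there is an $E\in\PP$ of dimension $d$. Send $\gamma\in B_0$ to $\gamma E$. For $j\ge1$, consider a tuple $\beta=(1,\gamma_1,\dots,\gamma_j)$. It has $j+1$ faces. So the reduced cycle $a(\partial\beta)$ is supported on a finite subposet of some $\PP(S)$ with $\dim S\le(j+1)s_{j-1}$. By Lemma \ref{cone}, it is the boundary of a chain in some $\PP(S')$ with $\dim S'\le s_j$. Let $a(\beta)$ be this chain, and extend equivariantly. This completes the induction.

Now Theorem \ref{crit}, with $\Lambda=\Gamma\cap\Gamma(3)$, gives the required character. The argument in \ref{pfcusp} gives the required manifold. \qed
\end{setup}

We have not tried to optimize the bound on $n$. Our method is homological, and it leaves the following open.

\begin{question}\label{Qfp}
For large $n$, can the group $\pi_1(M)$ in Theorem $\ref{Thcusp}$ be finitely presented?
\end{question}

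\end{document}
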